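\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ua}{\underline{a}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Blow-up for DNLS]{Blow-up for the derivative nonlinear Schr\"odinger equation with variable dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55; Secondary 35B44}
\keywords{Derivative nonlinear Schr\"odinger equation, blow-up, sharp mass threshold}

\begin{abstract}
We prove that any variation of the dispersion coefficient $a(x)$, however small, destroys the global well-posedness of the derivative nonlinear Schr\"odinger equation on the line and on the circle. All $H^1$-solutions of mass $m$ are global if and only if $m\le 2\pi\inf a$. Above this threshold, an open set of solutions blows up with a soliton profile at the rate $C/(T-t)$, with $C$ explicit. When $a$ is constant, every non-constant potential gives a solution whose $H^1$-norm grows linearly.
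\end{abstract}

\maketitle

\section{Introduction}

We consider the derivative nonlinear Schr\"odinger equation (DNLS) in an inhomogeneous medium:
\begin{align}\label{eq}
\begin{split}
i\p_tu+\p_x\big(a(x)\p_xu\big)&=i|u|^2\p_xu+V(x)u,\qquad x\in\X,\\
u(0)&=u_0\in H^1(\X).
\end{split}
\end{align}
Here $\X=\R$ or $\X=\T=\R/2\pi\mathbb Z$. The coefficients $a,V$ are real, smooth and bounded with all their derivatives, and $\ua:=\inf a>0$. If $a=1$, $V=0$ and $\X=\R$, then $q=u\exp(\frac i2\int_{-\infty}^x|u|^2)$ solves
\begin{equation}\label{KN}
i\p_tq+\p_x^2q=i\p_x(|q|^2q),
\end{equation}
which is a model for Alfv\'en waves \cite{Mj} and is completely integrable \cite{KN}. Equation \eqref{eq} conserves the mass and the energy
\[
M(u)=\int|u|^2dx,\qquad E(u)=\int a|u_x|^2-\frac12|u|^2\im(\bar uu_x)+V|u|^2\,dx,
\]
while the momentum $P(u)=\int\im(\bar uu_x)\,dx$ satisfies
\begin{equation}\label{Pdot}
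\dot P=-\int a'|u_x|^2dx-\int V'|u|^2dx.
\end{equation}

For \eqref{KN}, Hayashi and Ozawa \cite{HO} obtained global $H^1$-solutions when $M<2\pi$, from the sharp Gagliardo--Nirenberg inequality. For the quintic Schr\"odinger equation the analogous condition is sharp, but for \eqref{KN} it is not. Using the conservation of momentum, Wu \cite{Wu1,Wu2} reached $M<4\pi$, and Guo and Wu \cite{GW} gave a direct apriori estimate and extended the result to $H^{1/2}$. Bahouri and Perelman \cite{BP} then used integrability to remove the restriction on the mass. Global well-posedness is now known in $L^2(\R)$ \cite{HKNV}, and it has recently been proved for large data on the circle \cite{BP2}. The blow-up results that we know for this nonlinearity need a boundary \cite{Tan,Wu1}. See \cite{LSS} for numerical blow-up with higher powers.

It is natural to ask whether the absence of blow-up is a robust property of DNLS, or whether it depends on the medium being exactly homogeneous. We show that it depends on this. In every inhomogeneous medium the threshold falls from infinity back to that of Hayashi and Ozawa.

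\begin{thm}\label{thm1}
Assume that $a$ is not constant. If $m\le2\pi\ua$, all solutions of \eqref{eq} with mass $m$ are global. If $m>2\pi\ua$, there is an open subset of $H^1(\X)$, containing functions of mass $m$, whose solutions blow up in finite time, forward or backward.
\end{thm}

This applies, for instance, to $a=1+\e\cos x$ and $V=0$ for any $0<\e<1$. The blow-up can be described precisely. Let
\[
W(x)=\frac{2}{\cosh x-i\sinh x},\qquad W_{\lambda,X}(x)=\lambda^{1/2}W(\lambda(x-X)).
\]
On $\T$ we multiply $W_{\lambda,X}$ by a fixed cutoff equal to $1$ for $|x-X|\le1$. When $a=1$ and $V=0$, $e^{it}W$ is the standing soliton on $\R$, and
\begin{equation}\label{Wnum}
\norm W_2^2=\norm{W'}_2^2=2\pi,\qquad P(W)=4,\qquad E(W)=0.
\end{equation}
Our main result says that a concentrated soliton collapses on any background.

\begin{thm}\label{thm2}
Let $a'(x_0)<0$ and $\varphi\in L^2(\X)$. There is $\delta>0$ with the following property. If $\lambda>1/\delta$ and
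\begin{equation}\label{data}
\norm{u_0-\sqrt{a(x_0)}W_{\lambda,x_0}-\varphi}_2+\lambda^{-1}\norm{\p_x(u_0-\sqrt{a(x_0)}W_{\lambda,x_0})}_2<\delta,
\end{equation}
then $u$ blows up at a finite time $T>0$, and there is a point $x_*$ with $a'(x_*)<0$ such that
\begin{equation}\label{rate}
\lim_{t\to T}\,(T-t)\norm{u_x(t)}_2=\frac1{|a'(x_*)|}\sqrt{\frac{8a(x_*)}{\pi}}.
\end{equation}
Moreover, with $\lambda(t)=\frac{2}{\pi|a'(x_*)|(T-t)}$, there are $\gamma(t)\in\R$ and $X(t)\to x_*$ such that
\begin{equation}\label{profile}
\big\|\p_x\big(u(t)-e^{i\gamma(t)}\sqrt{a(x_*)}\,W_{\lambda(t),X(t)}\big)\big\|_2=o(\lambda(t)).
\end{equation}
\end{thm}

If $a'(x_0)>0$, the symmetry $u\mapsto\bar u(-t,-x)$ gives the same result backward in time. The stable rate \eqref{rate} is not the log-log rate of the quintic Schr\"odinger equation \cite{MR}. It has the same power as the stable rate of the critical KdV equation \cite{MMR}, but its constant is fixed by the medium.

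There is also a criterion which requires no closeness to a soliton.

\begin{thm}\label{thm3}
Let $J\ne\X$ be a compact interval with an interior point $x_1$ such that $a''(x_1)>0$ and $(x-x_1)a'(x)>0$ on $J\setminus\{x_1\}$. If $m<2\pi\inf_{\X\setminus J}a$, there is $C$ such that every solution with $M\le m$ and $E<-C$ blows up in finite time in both directions.
\end{thm}

When only the potential varies, we obtain blow-up in infinite time.

\begin{thm}\label{thm4}
Let $a=1$. Solutions with $M<2\pi$ are bounded in $H^1$, and solutions with $M=2\pi$ satisfy $\norm{u(t)}_{H^1}\les1+|t|$. If $V'(x_0)<0$, there is a global solution with $M=2\pi$ and
\[
\lim_{t\to+\infty}t^{-1}\norm{u_x(t)}_2=\sqrt{\pi^3/2}\;|V'(x_0)|.
\]
\end{thm}

In particular, on the circle every non-constant potential produces an unbounded orbit. We do not claim that all blow-up solutions are as in Theorem \ref{thm2}, nor that the radiation has a strong $L^2$-limit at time $T$.

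The idea of the proof is as follows. The soliton has zero energy and velocity but non-zero momentum, so that, as in \cite{Wu2,GW}, the momentum measures the concentration. A force therefore compresses the soliton instead of moving it, and \eqref{Pdot} becomes $\dot P\sim P^2$. We must show that the soliton does not leave the region where $a'<0$. The mass prevents it from moving to the left, and a localized virial identity prevents it from moving to the right. This identity uses the positivity of the exterior energy, as in Ogawa and Tsutsumi \cite{OT}. The background is controlled weakly in the gauge \eqref{KN}. For the exact law we follow one eigenvalue of the Lax operator of \eqref{KN}. It varies slowly, it gives the speed of the soliton, and this speed must tend to zero. (An eigenvalue is also followed in the stability proofs \cite{YFL,SWY} for \eqref{KN}.) The sign condition in Theorem \ref{thm3} is in the spirit of Merle \cite{Me2}, and Theorem \ref{thm4} uses the backward compactness method of \cite{Me1}.

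\section{Apriori estimates}

We write $\norm\cdot_p$ for the $L^p_x$-norm, and set
\[
\rho=|u|^2,\quad p=\im(\bar uu_x),\quad Du=u_x-\frac{i\rho}{4a}u,\quad
e=a|u_x|^2-\frac{\rho p}2=a|Du|^2-\frac{\rho^3}{16a}.
\]
Note that $|Du|^2=(\p_x|u|)^2+(\im\bar uDu)^2/\rho$ almost everywhere. A direct computation gives
\begin{align}
\p_t\rho&=-\p_x(2ap-\tfrac12\rho^2),\label{mass}\\
\frac d{dt}\int\phi p&=2\int\phi'e-\int\phi a'|u_x|^2-\int\big(\phi V'+\tfrac12(a\phi'')'\big)\rho\label{vir}
\end{align}
for $\phi\in C_b^3(\X)$. We begin with the local theory.

\begin{lem}\label{lwp}
For $u_0\in H^1$, \eqref{eq} has a unique maximal solution which is continuous in $H^1$ and has $u_x\in L^4_{t,x}$ on compact time intervals. It conserves $M$ and $E$ and satisfies \eqref{mass} and \eqref{vir}. At a finite endpoint of its lifespan, $\norm{u_x(t)}_2\to\infty$. If a sequence of solutions is bounded in $H^1$ on a compact time interval, a subsequence converges to a solution, weakly in $H^1$ at each time.
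\end{lem}

\begin{proof}
Take $y=\int_0^xa^{-1/2}$ as the variable and $a^{1/4}u$ as the unknown, still called $u$. With $b=1/a$ and a new smooth bounded potential $\tilde V$, we get
\[
u_t=iu_{yy}+b|u|^2u_y+\tfrac14b_y|u|^2u-i\tilde Vu.
\]
The derivative term is a real transport term. Thus $\frac d{dt}\norm u_{H^k}^2\les(1+\norm u_{H^2}^2)\norm u_{H^k}^2$ for $k\ge2$. Parabolic regularization, as in \cite{TF}, gives smooth solutions which last as long as the $H^2$-norm is bounded.

To work in $H^1$ we follow \cite{HO}. On the line let $\p^{-1}=\int_{-\infty}^y$ and $\beta=0$. On the circle let $\p^{-1}g$ be the primitive with mean zero of $g$ minus its mean, and let $\beta(t)$ be the mean of $b|u|^2$. Put $\Theta=\frac12\p^{-1}(b|u|^2)$ and
\[
Z(t,y)=\big[e^{-i\Theta}(u,u_y)\big]\Big(t,y-\int_0^t\beta\Big).
\]
We have $\p_t|u|^2=-j_y$ with $j=2\im(\bar uu_y)-\frac12b|u|^4$, so $\Theta_t=\frac12\p^{-1}(b_yj-(bj)_y)$. The first order terms cancel, and $Z_t=iZ_{yy}+G$. Here $G$ is a polynomial in $Z,\bar Z$, of degree at most two in the second component. Its coefficients involve only translates of fixed smooth functions, $\beta$, the mean of $bj$, and $\p^{-1}(b_yj)$. Hence, for solutions with $\norm u_{H^1}\le R$ on $[0,\tau]$, $\tau\le1$,
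\begin{gather*}
|G|\les_R(1+|Z|^2)|Z|,\qquad|G_y|\les_R(1+|Z|^2)(|Z|+|Z_y|),\\
|G_1-G_2|\les_R(1+|Z_1|^2+|Z_2|^2)\big(|Z_1-Z_2|+\norm{Z_1-Z_2}_{L^\infty L^2}|Z_1|\big).
\end{gather*}
The estimate $\norm{e^{it\p^2}f}_{L^4([0,\tau];L^4)}\les\tau^{1/8}\norm f_2$ holds on the line and on the circle \cite{Bo}. By duality and the Christ--Kiselev lemma, the norm of $\mathcal S=L^\infty L^2\cap L^4L^4$ satisfies
\[
\norm Z_{\mathcal S}\les\norm{Z(0)}_2+\tau^{1/8}\norm G_{L^\infty L^2+L^{4/3}L^{4/3}}.
\]
For $\tau$ depending only on $\norm{u_0}_{H^1}$, this bounds $Z$, $Z_y$ and $Z_1-Z_2$ in $\mathcal S$ in terms of their initial values (together with $\norm{u_0}_{H^1}$). So smooth solutions exist on $[0,\tau]$ and converge in $C_tH^1$ when their data converge in $H^1$. This gives existence, the identities and the blow-up alternative.

The difference estimate applies to any solution in $L^\infty_tH^1$ with $u_x\in L^4_{t,x}$, which gives uniqueness. Weak limits belong to this class, which gives the last claim.
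\end{proof}

Next we localize the sharp Gagliardo--Nirenberg inequality, using the mass as a variable (compare \cite{BL}).

\begin{lem}\label{GN}
Let $0\le\theta\in C_b^2(\X)$, and assume that $\theta$ vanishes somewhere if $\X=\T$. With $\mu=\int_{\{\theta>0\}}\rho$, we have
\begin{equation}\label{GN1}
\int\theta\rho^3\le\frac{4\mu^2}{\pi^2}\Big(\int\theta(\p_x|u|)^2+\norm{\theta''}_\infty\int_{\supp\theta'}\rho\Big).
\end{equation}
Consequently, if $\mu\le2\pi\sigma\inf_{\{\theta>0\}}a$, then
\begin{equation}\label{GN2}
\int\theta e\ge(1-\sigma^2)\int\theta a|Du|^2-C\sigma^2\norm{\theta''}_\infty\int_{\supp\theta'}\rho.
\end{equation}
\end{lem}

\begin{proof}
By approximation we may assume $f=|u|>0$. On a component of $\{\theta>0\}$ use the variable $N=\int^xf^2$, which ranges over an interval of length at most $\mu$. The function $g=\sqrt\theta f^2$ vanishes at both ends. Wirtinger's inequality gives
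\[
\int\theta f^6dx=\int g^2dN\le\frac{\mu^2}{\pi^2}\int g_N^2\,dN=\frac{\mu^2}{\pi^2}\int\Big(4\theta f_x^2+\theta'(f^2)_x+\frac{\theta'^2}{4\theta}f^2\Big)dx.
\]
Integrating by parts and using $\theta'^2\le2\norm{\theta''}_\infty\theta$, we obtain \eqref{GN1}. Then \eqref{GN2} follows from the formula for $e$.
\end{proof}

\begin{lem}\label{sub}
Let $\sigma<1$, $0<\ell\le1$ and $0\le\theta\in C_b^2(\X)$. Assume that
\[
\int_{I\cap\{\theta>0\}}\rho\le2\pi\sigma\inf_{I\cap\{\theta>0\}}a
\]
for every interval $I$ of length $\ell$. Then $\int\theta e\ge c\int\theta|u_x|^2-C\norm\theta_{C^2}$, where $c,C>0$ depend only on $a,\sigma,\ell$ and a bound for $M$.
\end{lem}

\begin{proof}
Split $\theta$ by a partition of unity at scale $\ell$. Apply \eqref{GN2} to each piece, and use $|u_x|^2\les|Du|^2+\rho^3$ together with \eqref{GN1}.
\end{proof}

Taking $\theta=1$, we see that solutions with $M<2\pi\ua$ are bounded in $H^1$. At the threshold we use the momentum, as in \cite{GW}.

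\begin{lem}\label{thr}
Solutions with $M\le2\pi\ua$ are global. If $a$ is constant, they satisfy $\norm{u_x(t)}_2\les1+|t|$.
\end{lem}

\begin{proof}
Let $\underline D$ be $D$ with $a$ replaced by $\ua$. Apply \eqref{GN1} with $\theta=1$ on $\R$, or with a partition of unity in two pieces on $\T$. This gives $\frac1{16\ua}\int\rho^3\le\ua\int(\p_x|u|)^2+C$. By energy conservation,
\[
\int(a-\ua)|u_x|^2+\ua\int\frac{(\im\bar u\underline Du)^2}{\rho}\le C.
\]
Since $P=\int\im(\bar u\underline Du)+\frac1{4\ua}\norm u_4^4$, we get $\norm u_4^4\les1+|P|$. The energy also gives
\[
\norm{u_x}_2^2\les1+\norm u_6^6\les1+\norm u_4^{16/3}\norm u_{H^1}^{2/3},
\]
so $\norm{u_x}_2\les1+|P|$. Finally $a'^2\le2\norm{a''}_\infty(a-\ua)$. By \eqref{Pdot} and Cauchy--Schwarz, $|\dot P|\les1+\norm{u_x}_2\les1+|P|$, and Gronwall's inequality applies. If $a$ is constant, then $|\dot P|\les1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
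Choose a compact interval $J'$ inside the interior of $J$, containing $x_1$, with $m<2\pi\inf_{\X\setminus J'}a$. Let $0\le\chi\le1$ be smooth and supported in $J$, with $\chi=1$ on $J'$ and $(x-x_1)\chi'\le0$. Put $\phi=(x-x_1)\chi$. Then $\phi a'\ge c\phi^2$, and Lemma \ref{sub} applies to $\theta=1-\phi'\ge0$. By \eqref{vir}, $Y=\int\phi p$ satisfies
\[
\dot Y\le2E+C-c\norm{\phi u_x}_2^2\le-1-cY^2/m
\]
when $E$ is sufficiently negative. Thus the lifespan is bounded.
\end{proof}

\section{Finite time blow-up}

Fix $x_0\in\X$ and $\varphi\in L^2$, and write $a_0=a(x_0)$ and $\kappa=\norm{u_x}_2/\sqrt{2\pi a_0}$. We say that $u$ is \emph{$\eta$-concentrated} if
\begin{gather}
\kappa\ge\eta^{-2},\qquad E(u)\le\eta\kappa^2,\label{B1}\\
\big\||u|-|\varphi|\big\|_2^2\le2\pi a_0+\eta,\label{B2}\\
\int_{|x-x_0|\le\eta}\rho\ge2\pi a_0-\ua.\label{B3}
\end{gather}
Below, $\e$ denotes quantities which tend to $0$ with $\eta$, uniformly in $u$. Let $0\le\chi\le1$ be a cutoff at scale $\eta$, equal to $1$ for $|x-x_0|\le2\eta$ and supported in $|x-x_0|<3\eta$. We also regard $\chi u$ as a function on $\R$.

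\begin{lem}\label{prof}
If $\eta$ is small and $u$ is $\eta$-concentrated, there are $\gamma$ and $X$, with $|X-x_0|\le2\eta$, such that $w=e^{i\gamma}\sqrt{a_0}W_{\kappa,X}$ satisfies
\begin{gather}
\norm{\p_x(u-w)}_2+\norm{\p_x(\chi u-w)}_2\le\e\kappa,\qquad\norm{\chi u-w}_2\le\e,\label{close}\\
\norm{p-\im(\bar ww_x)}_1\le\e\kappa,\qquad P=(4a_0+O(\e))\kappa.\label{pclose}
\end{gather}
Moreover, there are $R_0,c,C$ independent of $\eta$ such that
\begin{equation}\label{core}
\int_{|x-X|\le R_0/\kappa}\rho\ge2\pi a_0-\ua/2,
\end{equation}
and, for every $\theta\ge0$ which vanishes for $|x-X|\le R_0/\kappa$,
\begin{equation}\label{ext}
\int\theta e\ge c\int\theta|u_x|^2-C\norm\theta_{C^2}.
\end{equation}
\end{lem}

\begin{proof}
Fix $\ell$ so that $\norm\varphi_{L^2(I)}^2\le\ua/4$ whenever $|I|\le\ell$. By \eqref{B2} and \eqref{B3}, the function $|u|-|\varphi|$ has mass at most $\ua+\e$ in the region $|x-x_0|>\eta$. So the part of such an interval $I$ lying in this region carries a mass of $u$ of at most $\pi\ua$.

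Let $\theta$ vanish for $|x-x_0|\le\eta$ and equal $1$ for $|x-x_0|\ge2\eta$. Lemma \ref{sub} gives $\int\theta e\ge c\int\theta|u_x|^2-\e\kappa^2$. Also \eqref{GN2}, with $\sigma\le1+\e$, gives $\int(1-\theta)e\ge-\e\kappa^2$. By \eqref{B1} we conclude that $\norm{\p_x((1-\chi)u)}_2\le\e\kappa$.

Rescale $a_0^{-1/2}\chi u$ by $\kappa$ in the $L^2$-invariant way to get a function $f$, and put $v=f\exp(-\frac i4\int^x|f|^2)$. Then
\[
\norm v_2^2\le2\pi+\e,\qquad\norm{v'}_2\sim1,\qquad\norm{v'}_2^2-\tfrac1{16}\norm v_6^6\le\e.
\]
By the variational characterization of the ground state \cite{We}, such a function is $\e$-close in $H^1$ to $|W|$, up to phase, translation and scaling. Since $W=|W|\exp(\frac i4\int_0^x|W|^2)$, the function $f$ is close to $W$ up to the same symmetries. The scaling factor is close to $1$ by \eqref{Wnum} and the definition of $\kappa$. This proves \eqref{close} and \eqref{core}, and \eqref{B3} then forces $|X-x_0|\le2\eta$.

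For \eqref{pclose}, expand $p$ using $\norm{u-w}_2\les1$, $\norm{u-w}_\infty\le\e\kappa^{1/2}$ and $\norm{w_x}_1\les\kappa^{1/2}$. Finally \eqref{ext} follows from \eqref{core} by the argument at the beginning of the proof.
\end{proof}

The center $X$ is determined up to $O(1/\kappa)$. We replace it by a differentiable one. Fix an odd $h\in C_c^\infty(\R)$ with $h(y)=y$ for $|y|\le2$ and $-10^{-3}\le h'\le1$.

\begin{lem}\label{center}
Let $u(t)$ be an $\eta$-concentrated solution on a time interval, with $\eta$ small, and let $r=P^{-1/2}$ or $r=P^{-1/4}$. There is a $C^1$ function $\xi(t)$ with $|\xi-X|\le r/2$ such that, with $h'$ evaluated at $(x-\xi)/r$,
\begin{gather}
\dot\xi\int h'p=2\int h'e+\mathcal R,\qquad\int h'p=(1+O(\e))P,\label{xi}\\
|\mathcal R|\les r^{-2}\int_{|x-X|\ge r}\rho+r\big(\norm{a'}_\infty P^2+1\big).\notag
\end{gather}
\end{lem}

\begin{proof}
Let $\Phi(t,\xi)=\int h((x-\xi)/r)\,p\,dx$. For $|\xi-X|\le r$, \eqref{pclose} and $r\kappa\gg1$ give
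\[
\Phi=P\Big(\frac{X-\xi}r+O(\e)\Big),\qquad\p_\xi\Phi=-\frac Pr(1+O(\e)).
\]
Hence $\Phi$ has a unique zero $\xi(t)$ in this range, and it is $C^1$ by the implicit function theorem. Differentiate $\Phi(t,\xi(t))=0$, multiply by $r$, and use \eqref{vir} with $\phi=rh((x-\xi)/r)$. Note that $\phi''=0$ for $|x-X|\le r$. The term containing $\dot r$ is $O(|\dot r|P)=O(r|\dot P|)$, which is bounded by \eqref{Pdot}.
\end{proof}

We can now prove the first part of Theorem \ref{thm2}.

\begin{lem}\label{blow}
Let $a'(x_0)<0$, let $\eta$ be small, and let $\delta$ be small in terms of $\eta$. Under \eqref{data}, the forward lifespan $T$ is finite. On $[0,T)$ the solution is $\eta$-concentrated, $|X-x_0|\le\eta/2$ and $\dot P\sim P^2\sim\kappa^2$. Moreover, $X(t)$ has a limit $x_*$ as $t\to T$.
\end{lem}

\begin{proof}
Here $o(1)$ refers to $\delta\to0$ with $\eta$ fixed. By \eqref{data} and \eqref{Wnum},
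\[
M=2\pi a_0+\norm\varphi_2^2+o(1),\qquad E=o(\lambda^2),\qquad\kappa(0)=(1+o(1))\lambda.
\]
So \eqref{B1}--\eqref{B3} hold strictly at $t=0$. We assume that they hold on $[0,t_1]$ and improve them.

\emph{Step 1. The momentum.} By \eqref{Pdot}, \eqref{close} and \eqref{pclose},
\begin{equation}\label{ric}
\dot P=\Big(\frac{\pi|a'(x_0)|}{8a_0}+O(\e)\Big)P^2.
\end{equation}
Thus $P$ increases and $\kappa\ge\lambda/2$, which improves \eqref{B1}. Also $t_1\les\lambda^{-1}$.

\emph{Step 2. The background.} By \eqref{mass} there is $N(t,x)$, defined for $x\in\R$, with $N_x=\rho$, $N_t=\frac12\rho^2-2ap$ and $N(0,x_0)=0$. Put
\[
q=ue^{iN/(2a)},\qquad B=-\frac{a'N}{2a}.
\]
Using $\rho q_x=(\frac12\rho_x+i\im\bar qq_x)q$, we find
\begin{equation}\label{qeq}
q_t=i(aq_x)_x+\big((\rho+2B)q\big)_x-B_xq-i\Big(\frac{B(\rho+B)}a+V\Big)q.
\end{equation}
Let $\Omega=\R$ if $\X=\R$, and $\Omega=(x_0-\pi,x_0+\pi)$ if $\X=\T$. Let $\psi\in C_c^\infty(\Omega)$. The oscillation of $N(t)$ on $\Omega$ is at most $M$, and $\norm{N_t}_{L^1(\Omega)}\les P$. By \eqref{ric}, $|N|\les L:=1+\log(P/P(0))$ on $\Omega$. Since $\norm u_3^3\les P^{1/2}$, \eqref{qeq} gives
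\[
\Big|\int(q(t)-q(0))\bar\psi\Big|\les_\psi\int_0^tL^2P^{1/2}\,dt'\les\int_{P(0)}^\infty L^2P^{-3/2}\,dP\les\lambda^{-1/2}.
\]
As $\delta\to0$, the function $q(0)$ converges weakly in $L^2(\Omega)$ to
\[
\tilde\varphi=\varphi\exp\Big(\frac i{2a}\Big(\pi a_0\operatorname{sgn}(x-x_0)+\int_{x_0}^x|\varphi|^2\Big)\Big).
\]
Approximating $\tilde\varphi$ by $\psi$, we get $\int_\Omega q(t)\bar{\tilde\varphi}=\norm\varphi_2^2+o(1)$, uniformly on $[0,t_1]$. Therefore
\begin{equation}\label{B2+}
\big\||u(t)|-|\varphi|\big\|_2^2\le\norm{q(t)-\tilde\varphi}_{L^2(\Omega)}^2=2\pi a_0+o(1),
\end{equation}
which improves \eqref{B2}.

\emph{Step 3. The soliton does not move to the left.} Suppose that $X\le x_0-\eta/2$ at some time. Then $a\ge a_0+c\eta$ on $J=\{|x-X|\le\eta/4\}$. Choose $\ell\le\eta/8$, independent of $\delta$, so that $\norm\varphi_{L^2(I)}\ll\eta$ whenever $|I|\le\ell$.

If $I\subset J$, then \eqref{B2+} gives $\int_I\rho\le2\pi(1-c'\eta)\inf_Ia$. Otherwise $I$ does not meet $\{|x-X|\le R_0/\kappa\}$, and \eqref{core} gives $\int_I\rho\le\pi\ua$. So Lemma \ref{sub} with $\theta=1$ yields $E\ge c_\eta\kappa^2-C_\eta$. This contradicts $E=o(\lambda^2)$.

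\emph{Step 4. The soliton does not move to the right.} Use Lemma \ref{center} with $r=P^{-1/2}$. By \eqref{ext} with $\theta=1-h'$, we have $\int h'e\le E+CP$. Hence
\[
\dot\xi\le C\big(|E|P^{-1}+P^{1/2}\big).
\]
In view of \eqref{ric}, for a large constant $C'$,
\begin{equation}\label{mono}
\xi+C'\big(|E|P^{-2}+P^{-1/2}\big)\quad\text{is non-increasing.}
\end{equation}
At $t=0$ this quantity is $x_0+o(1)$. Thus $X\le x_0+o(1)$.

Steps 3 and 4 give $|X-x_0|\le\eta/2$, and then \eqref{core} improves \eqref{B3}. By continuity all the estimates hold on $[0,T)$, and $T\les\lambda^{-1}$. Lemma \ref{lwp} gives $P\to\infty$ as $t\to T$. By \eqref{mono}, $\xi$ converges, and so does $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The first claim is Lemma \ref{thr}. If $m>2\pi\ua$, there is $x_0$ with $2\pi a(x_0)<m$ and $a'(x_0)\ne0$. By symmetry we may assume $a'(x_0)<0$. Take $\varphi\in H^1$ with mass $m-2\pi a(x_0)$. For large $\lambda$, a multiple of $\sqrt{a_0}W_{\lambda,x_0}+\varphi$ has mass $m$ and satisfies the open condition \eqref{data}. Lemma \ref{blow} applies.
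\end{proof}

\section{Proof of the main theorem}

To prove \eqref{rate} and \eqref{profile}, we use the homogeneous equation
\begin{equation}\label{hom}
v_t=iv_{xx}+|v|^2v_x,\qquad x\in\R,
\end{equation}
with energy $E_0(v)=\int|v_x|^2-\frac12|v|^2\im(\bar vv_x)$. Its solutions are unique in $C_tH^s$ for $s>1/2$ \cite{MY}. For $\re k>0$ consider
\[
\Psi_x=\mathcal U\Psi,\qquad\mathcal U=\begin{pmatrix}\frac k2-\frac i4|v|^2&\frac i2v\\[2pt] k\bar v&-\frac k2+\frac i4|v|^2\end{pmatrix}.
\]
A diagonal gauge transformation turns this into the Kaup--Newell system for \eqref{KN}, with spectral parameter $\zeta^2=ik/2$. Let $\Psi_-\sim e^{kx/2}(1,0)$ as $x\to-\infty$ and $\Psi_+\sim e^{-kx/2}(0,1)$ as $x\to+\infty$ be the Jost solutions. Put
\[
A(k;v)=e^{-iM(v)/4}\det(\Psi_-,\Psi_+).
\]
At a zero of $A$ we write $\Psi_-=\beta\Psi_+$. We recall the following facts from \cite{KN,Lee} and \cite[Section 2]{BP}, in the present normalization.

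\begin{enumerate}
\item[(F1)] The Jost solutions are analytic in $k$ and smooth in $v\in L^2$, and $|\Psi_\pm|\les e^{\mp x\re k/2}$ locally uniformly in $(k,v)$. Also $A(k;v)\to e^{-iM(v)/2}$ as $k\downarrow0$. These facts follow from the Volterra series.
\item[(F2)] Along \eqref{hom}, $A$ is conserved and $|\beta(t)|=|\beta(0)|e^{t\im k^2}$. This is classical for Schwartz solutions, and it extends to simple zeros of $H^1$-solutions by continuity.
\item[(F3)] For $v$ in a dense set of Schwartz functions, $A$ has finitely many zeros $k_j$, and there is a measure $\nu\ge0$ on $\R$ such that
\begin{gather*}
A(k)=\prod_j\frac{k-k_j}{k+\bar k_j}\,\exp\Big(-\frac12\int\frac{s\,d\nu(s)}{k-is}\Big),\\
M=\sum_j(2\pi-4\arg k_j)+\nu(\R),\qquad E_0=2\sum_j\im k_j^2+\int s^2d\nu(s).
\end{gather*}
\end{enumerate}

With $N=\int_{-\infty}^x|W|^2$ we have $W'=e^{iN/2}W$. From this one checks that, for $v=W$,
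\[
\Psi_-=\frac{e^{kx/2}}{k+1}\big(e^{-iN/4}+ke^{iN/4},\;k\bar We^{iN/4}\big),\qquad A(k;W)=\frac{k-1}{k+1}.
\]
So on a small ball $\mathcal O\subset H^1(\R)$ centered at $W$, the function $A$ has a simple zero $k_1(v)$ near $1$, which is smooth in $v$. We say that $v$ is \emph{near a soliton with scale $\mu$ and center $Y$} if $v=e^{i\gamma}\mu^{1/2}f(\mu(\cdot-Y))$ with $f\in\mathcal O$. Then $k_1(v):=\mu k_1(f)$ is the zero of $A(\cdot;v)$ near $\mu$.

\begin{lem}\label{spec}
If $\mathcal O$ is small enough, the following hold.
\begin{enumerate}
\item[(a)] On $\mathcal O$ we have $dk_1(v)w=\int(G_1w+G_2\bar w)$ with $\norm{e^{|x|/2}G_j}_{H^1}\les1$, and $dk_1(v)(iv_{xx}+|v|^2v_x)=0$. In particular $k_1$ is weakly sequentially continuous on $\mathcal O$.
\item[(b)] Let $v$ solve \eqref{hom} on $[0,S]$ and stay near a soliton with scale in $[\frac12,2]$ and center $Y(t)$. Then $|Y(S)-Y(0)-2S\im k_1|\le C_1$, with $C_1$ independent of $S$.
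\item[(c)] If $v\in\mathcal O$, $k_1(v)$ is real and $E_0(v)\le0$, then $v=e^{i\gamma}W_{\mu,Y}$ for some $\gamma,\mu,Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Variation of constants gives
\[
dk_1\cdot\p_k\det(\Psi_-,\Psi_+)=-\int\det\big((d_v\mathcal U)\Psi_-,\Psi_+\big)dx.
\]
At $k=k_1$ we have $\Psi_-=\beta\Psi_+$ with $|\beta|\sim1$. So both solutions and their derivatives are $O(e^{-|x|\re k_1/2})$, which gives the bound on $G_j$. The identity follows from (F2) and density. Weak continuity follows by integrating $dk_1$ along segments.

(b) Translation by $Y$ multiplies $\beta$ by $e^{k_1Y}$, and scaling multiplies it by $\mu^{1/2}$. Hence $\log|\beta(t)|=Y(t)\re k_1+O(1)$. Now apply (F2).

(c) Approximate $v$ in $H^1$ by functions as in (F3), and put $m_j=2\pi-4\arg k_j>0$. Since $M$ and $m_1$ are close to $2\pi$, we have $\sum_{j\ge2}m_j+\nu(\R)<1$. For $j\ge2$ it follows that
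\[
2\im k_j^2\ge\tfrac12m_j|k_j|^2,\qquad\re k_j\le\tfrac14m_j|k_j|.
\]
By the hypotheses and the formula for $E_0$, the quantity $\sum_{j\ge2}m_j|k_j|^2+\int s^2d\nu$ tends to zero along the approximation. By Cauchy--Schwarz, so does $\sum_{j\ge2}\re k_j+\int|s|d\nu$. Therefore
\[
A(k;v)=\frac{k-k_1}{k+k_1}\qquad(k>0).
\]
Letting $k\downarrow0$ gives $e^{-iM/2}=-1$, so $M(v)=2\pi$. Since $E_0(v)\le0$, the function $v\exp(-\frac i4\int^x|v|^2)$ is an extremizer of the sharp Gagliardo--Nirenberg inequality. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $u$ be as in Lemma \ref{blow}. Write $a_*=a(x_*)$ and $U=a^{-1/2}\chi u$. If $\eta$ is small, \eqref{close} shows that $U(t)$ is near a soliton with scale $\kappa(t)$ and center $X(t)$, and even that the corresponding $f$ lies in the ball of half the radius of $\mathcal O$. Moreover
\begin{equation}\label{Ueq}
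U_t=a(x)\big(iU_{xx}+|U|^2U_x\big)+R_1+R_2,
\end{equation}
where $\norm{R_1}_2\les\kappa$, $\norm{R_2}_2\les\kappa^2$, and $R_2$ is supported in $|x-X|\ge\eta$. Put $k(t)=k_1(U(t))$ and $\vartheta=\arg k$.

\emph{Step 1. $\vartheta$ varies slowly.} The gradient of $k_1$ at $U$ has the form $\kappa^{3/2}G_j(\kappa(x-X))$. By Lemma \ref{spec}(a), when we compute $\dot k$ from \eqref{Ueq} we may replace $a(x)$ by $a(x)-a(X)$. The gradient has $L^2$-norm $O(\kappa)$. Its product with $a-a(X)$ has $L^2$-norm $O(1)$ and $H^1$-norm $O(\kappa)$. The contribution of $R_2$ is exponentially small. After one integration by parts we get $|\dot k|\les\kappa^2$. Since $|k|\sim\kappa$,
\begin{equation}\label{slow}
|\dot\vartheta|\les\kappa\sim\frac d{dt}\log P.
\end{equation}

\emph{Step 2. Limits.} Let $t_n\to T$, $\kappa_n=\kappa(t_n)$ and $S>0$. Define
\[
U_n(\tau,y)=e^{-i\gamma(t_n)}\kappa_n^{-1/2}\,U\Big(t_n+\frac\tau{a_*\kappa_n^2},\,X(t_n)+\frac y{\kappa_n}\Big),\qquad0\le\tau\le S.
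\]
This makes sense for large $n$ because $T-t_n\sim\kappa_n^{-1}$. On this time window $\kappa/\kappa_n\in[\frac12,2]$. By \eqref{Ueq}, a subsequence converges, weakly in $H^1$ for each $\tau$, to a solution $v\in L^\infty_\tau H^1\cap W_\tau^{1,\infty}H^{-1}$ of \eqref{hom}. By \cite{MY}, $v$ is the usual $H^1$-solution.

The rescaled centers remain bounded for each $\tau$. Otherwise $v(\tau)$ would have small mass, whereas $v(0)\in\mathcal O$. Thus $v$ satisfies the assumptions of Lemma \ref{spec}(b), and $k_1(v)=\lim k(t_n)/\kappa_n$ by Lemma \ref{spec}(a). As the sequence $t_n$ was arbitrary,
\begin{equation}\label{drift}
\limsup_{t\to T}\Big|\kappa\Big(X\Big(t+\frac S{a_*\kappa^2}\Big)-X(t)\Big)-2S\frac{\im k}\kappa\Big|\le C_1,
\end{equation}
where $\kappa$ and $k$ are evaluated at $t$.

\emph{Step 3. $\vartheta\to0$.} Suppose that $|\vartheta(t_n)|\ge2\omega>0$ along some $t_n\to T$. By \eqref{slow}, $\vartheta$ keeps its sign and $|\vartheta|\ge\omega$ on an interval $[t_n,t_n']$ on which $\log P$ increases by $c\omega$. Fix $S\gg(C_1+1)/\omega$ and divide this interval into consecutive windows of length $S/(a_*\kappa^2)$.

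By \eqref{drift}, in each complete window $X$ moves by at least $1/\kappa$, always in the same direction, while $\log P$ increases by $O(S/\kappa)$. So $X$ moves by at least $c'\omega/S$ within $[t_n,t_n']$, for all large $n$. This contradicts $X(t)\to x_*$.

\emph{Step 4. Conclusion.} Take any $t_n\to T$, and let $v_0$ be a weak limit of $U_n(0)$ as in Step 2. By Step 3, $k_1(v_0)$ is real. Let $\theta_R$ vanish for $|x-X|\le R/\kappa_n$ and equal $1$ for $|x-X|\ge2R/\kappa_n$. For $R\ge R_0$, \eqref{ext} and energy conservation give, at time $t_n$,
\[
\int(1-\theta_R)e+c\int\theta_R|u_x|^2\le C+CR^{-2}\kappa_n^2.
\]
Divide by $a_*^2\kappa_n^2$, and let $n\to\infty$ and then $R\to\infty$. Since $U_n(0)\to v_0$ locally uniformly, we obtain
\[
E_0(v_0)+c'\limsup_{n\to\infty}\kappa_n^{-2}\norm{\p_x(u(t_n)-w_n)}_2^2\le0,
\]
where $w_n=e^{i\gamma(t_n)}\sqrt{a_*\kappa_n}\,v_0(\kappa_n(x-X(t_n)))$, cut off as usual on $\T$. In particular $E_0(v_0)\le0$. By Lemma \ref{spec}(c), $v_0$ is a soliton. Then $E_0(v_0)=0$, and the limit superior vanishes.

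Thus, with $\tilde\lambda=\norm{u_x}_2/\sqrt{2\pi a_*}$ and after adjusting $\gamma$ and $X$, \eqref{profile} holds with $\tilde\lambda$ in place of $\lambda(t)$. As in \eqref{pclose} and \eqref{ric}, we deduce
\[
P=(4a_*+o(1))\tilde\lambda,\qquad\dot P=\Big(\frac{\pi|a'(x_*)|}{8a_*}+o(1)\Big)P^2.
\]
Integrating from $t$ to $T$ gives $\tilde\lambda=(1+o(1))\lambda(t)$. This proves \eqref{rate} and \eqref{profile}.
\end{proof}

\section{Proof of Theorem \ref{thm4}}

The upper bounds were proved in Section 2. Let $a=1$, $\varphi=0$ and $F=-2\pi V'(x_0)>0$. Fix $\eta$ small and then $P_0$ large. For large $n$, let $u_n$ be the global solution of mass $2\pi$ whose value at $t=0$ is a positive multiple of $W_{n,x_0}$. Then $E(u_n)=2\pi V(x_0)+O(1/n)$.

Define $\xi$ by Lemma \ref{center} with $r=P^{-1/4}$. Let $[-t_n,0]$ be the largest interval on which $u_n$ is $\eta$-concentrated and
\begin{equation}\label{boot}
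P\ge P_0,\qquad|\xi-x_0|\le P^{-1/8}.
\end{equation}
We claim that $P(-t_n)=P_0$. By \eqref{pclose}, \eqref{core} and \eqref{boot}, the conditions \eqref{B1}--\eqref{B3} hold strictly on this interval. So it suffices to improve the bound on $\xi$.

Let $\mu=\int_{|x-X|\ge r}\rho$. Let $\theta$ be a cutoff equal to $1$ for $|x-X|\le r/2$ and supported in $|x-X|<r$. By \eqref{GN2} with $\sigma=1-\mu/2\pi$ and \eqref{close}, we have $\int\theta e\ge c\mu P^2-Cr^{-2}$. Also $\int(1-\theta)e\ge-Cr^{-2}$. Since $\int e\le C$, we obtain
\begin{equation}\label{mu}
\mu\les P^{-3/2},\qquad\dot P=F+O(P^{-1/8}),
\end{equation}
where the second estimate uses \eqref{Pdot}. In particular $P$ is increasing and $t_n$ is finite.

Now let $\theta$ be either $1$ or $h'+10^{-3}$. Both are non-negative and constant for $|x-X|\le r$. Split $\theta$ by a cutoff at scale $r$ which equals $1$ on this set, and apply \eqref{GN2} with $\sigma=1$ to the two pieces. This gives
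\begin{equation}\label{pos}
\int\theta e\ge-Cr^{-2}\mu\ge-CP^{-1}.
\end{equation}
On the other hand, energy conservation gives
\[
\int e=2\pi\big(V(x_0)-V(\xi)\big)+O(r).
\]
By \eqref{pos} with $\theta=1$, it follows that $\xi\ge x_0-CP^{-1/4}$. By \eqref{boot}, it also follows that $\int e\le2FP^{-1/8}$. Then \eqref{xi} and \eqref{pos} with $\theta=h'+10^{-3}$ yield
\[
\dot\xi\int h'p\ge-2\cdot10^{-3}\int e-CP^{-1/4}\ge-5\cdot10^{-3}FP^{-1/8}.
\]
Since $\int h'p\ge P/2$ and $\dot P\ge F/2$, we have $d\xi/dP\ge-\frac1{50}P^{-9/8}$. Integrating up to $t=0$ gives $\xi\le x_0+\frac12P^{-1/8}$. This proves the claim.

Translate time so that the interval becomes $[0,t_n]$. By \eqref{mu} we have $t_n\to\infty$, and on $[0,t_n]$, uniformly in $n$,
\[
|P(u_n(t))-Ft|\les(1+t)^{7/8},\qquad\norm{u_n(t)}_{H^1}\les1+t.
\]
Also, the mass of $u_n(t)$ outside $\{|x-x_0|\le C(1+t)^{-1/8}\}$ is $O((1+t)^{-3/2})$. By Lemma \ref{lwp}, a subsequence converges weakly to a solution $u$ on $[0,\infty)$. The last estimate and mass conservation show that $M(u)=2\pi$, so $u$ is global.

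The convergence is therefore strong in $L^2$, and $P(u_n(t))\to P(u(t))$. Hence $P(u(t))/t\to F$. In particular $\norm{u_x(t)}_2\to\infty$, and for every $\eta>0$ the solution is $\eta$-concentrated at all large times. By \eqref{pclose}, $P/\kappa\to4$. We conclude that
\[
\lim_{t\to\infty}t^{-1}\norm{u_x(t)}_2=\frac{\sqrt{2\pi}}4F=\sqrt{\pi^3/2}\;|V'(x_0)|.\qquad\qed
\]

\end{document}
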